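# Common zeros of theta constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $g\ge 100$ and $s\le g^2/200$, we prove that any $s$ linearly independent theta constants cut out a normal complete intersection at every simple abelian variety where they vanish, and that all these abelian varieties lie on one irreducible component. For $g\ge200$, the whole zero locus has the expected dimension if $s\le g-1$ and is irreducible if $s\le g-2$. These last two bounds are optimal.

## 1. Introduction

Let $\mathbb H_g$ be the Siegel upper half-space, and let $A_\tau=\mathbb C^g/\Lambda_\tau$, with $\Lambda_\tau=\tau\mathbb Z^g+\mathbb Z^g$, be the principally polarized abelian variety attached to $\tau\in\mathbb H_g$. Write $\mathbf e(x)=e^{2\pi ix}$. By a *theta constant* we mean a finite $\mathbb C$-linear combination of the functions

$$\theta[\varepsilon,\eta](\tau)=\sum_{\xi\in\varepsilon+\mathbb Z^g}\mathbf e\big(\tfrac12\xi^t\tau\xi+\xi^t\eta\big),\qquad \varepsilon,\eta\in\mathbb Q^g.$$

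The function $\theta[\varepsilon,\eta]$ vanishes at $\tau$ exactly when the torsion point $\tau\varepsilon+\eta$ lies on the theta divisor of $A_\tau$. The even half-integral characteristics give the classical thetanulls.

Freitag [Fr1, Fr2] proved that the theta-null divisor is irreducible for $g\ge3$. Its singular locus was studied by Grushevsky and Salvati Manni [GS]. They showed that the components which reach the rank one boundary have codimension at least $g$, and conjectured that the minimal codimension is $2g-2$, a value attained by products.

Less is known about several theta constants at once. Debarre [De] studied the simultaneous vanishing of thetanulls in dimension four. In general the equations can be very far from independent: exponentially many thetanulls vanish on products, on hyperelliptic Jacobians, and on the abelian varieties attached to Gaussian lattices [Be]. This raises the question of how many theta constants can be imposed before their common zero locus becomes too large or reducible.

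We answer this question in large dimension. Call $\tau$ *simple* if $A_\tau$ is simple. The main point is an estimate for a single theta constant $F$, whose singular locus we denote by $\operatorname{Sing}F=\{F=dF=0\}\subset\mathbb H_g$.

**Theorem A.** *Let $g\ge100$ and let $F\neq0$ be a theta constant. Every irreducible component of $\operatorname{Sing}F$ that contains a simple point has codimension greater than $g^2/100$.*

For $N\ge3$, we say that $F$ has *level $N$* if $F^2$ is a modular form of weight one for the principal congruence subgroup $\Gamma_g(N)$. This holds for all sufficiently divisible $N$, and then $F$ defines a divisor on $\mathcal A_g(N)=\Gamma_g(N)\backslash\mathbb H_g$.

**Theorem B.** *Let $g\ge100$ and $1\le s\le g^2/200$. Let $V\subset\mathcal A_g(N)$ be the zero scheme of $s$ linearly independent theta constants of level $N$. Then $V$ is normal of codimension $s$ at each of its simple points, and exactly one irreducible component of $V$ contains simple points.*

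Since $\dim\mathcal A_g=g(g+1)/2$, this range has the largest possible order of magnitude. Non-simple abelian varieties occur only in codimension at least $g-1$, so we obtain the exact answer for the whole zero locus.

**Corollary C.** *Let $g\ge200$. The zero scheme in $\mathcal A_g(N)$ of any $s$ linearly independent theta constants of level $N$ has pure codimension $s$ if $s\le g-1$. It is reduced and irreducible if $s\le g-2$. Neither bound on $s$ can be improved.*

**Corollary D.** *Let $g\ge100$, and let $Z\subset\mathcal A_g$ be an irreducible subvariety of codimension $k\le g^2/200$ containing a simple abelian variety. For a very general member of $Z$, a symmetric theta divisor contains at most $k$ pairs $\{\pm x\}$ of torsion points besides the odd two-torsion points.*

We have not optimized the constants $100$ and $200$, and the question remains open in smaller dimension.

Theorem A is proved in Section 3 by repeated rank one degeneration. This method goes back to Mumford [Mu], and was applied to singularities of theta divisors in [CG] and [GS]. In particular, tangencies between translates of a divisor are used as in Ciliberto and van der Geer [CG].

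To iterate the degeneration we need boundary points whose abelian part is still simple. They are provided by Proposition 3.3. Its proof combines the Ax–Schanuel theorem with Hecke translates, as in [ES, KU, GMST]. The idea of letting an elliptic factor vary comes from [GMST], where compact Shimura varieties of the size we need also appear.

Section 4 contains the proofs of Theorem B and the corollaries. The passage from one equation to several is the one used for polynomials in [AH].

## 2. Preliminaries

We work over $\mathbb C$, and set $\dim\emptyset=-\infty$.

### 2.1. The moduli space $\mathcal A_g(N)$

We refer to [BL, GH, Mu] for the standard facts recalled here.

A *subvariety* of $\mathbb H_g$ is an irreducible component $Y$ of the preimage of a closed algebraic subset of some $\mathcal A_g(N)$. It is *simple* if it contains a simple point. For $\Gamma=\Gamma_g(N)$ with any $N\ge3$, the image of $Y$ in $\mathcal A_g(N)$ is closed and algebraic, with preimage $\Gamma Y$.

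The *degree* of an abelian subvariety is the Pfaffian of the induced polarization. Complementary abelian subvarieties have the same degree [BL, §12.1]. Let $\mathcal N_d$ be the locus where $A_\tau$ has a nonzero proper abelian subvariety of degree at most $d$. We use this notation in every dimension, both in Siegel space and in its quotients.

The locus $\mathcal N_d\subset\mathcal A_g(N)$ is closed and algebraic, of codimension at least $g-1$. By Baire's theorem, a closed algebraic subset without simple points lies in some $\mathcal N_d$. Likewise, if an irreducible analytic set has a simple point, then its very general point is simple.

Write

$$\tau=\begin{pmatrix}w&b^t\\ b&\tau'\end{pmatrix},\qquad w\in\mathbb H_1,\quad b\in\mathbb C^{g-1},\quad\tau'\in\mathbb H_{g-1}.$$

The rank one partial compactification of $\mathcal A_g(N)$ is a smooth algebraic variety. It has a boundary divisor $\Delta$ corresponding to $\operatorname{Im}w\to\infty$, which is an abelian scheme over $\mathcal A_{g-1}(N)$. Along $\Delta$, the functions $(\tau',b,\mathbf e(w/N))$ are local coordinates.

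**Lemma 2.1.** *Let $g\ge7$, and let $Y\subset\mathbb H_g$ be a simple subvariety of codimension less than $(g^2+g)/6$. Then its very general point is Hodge generic, that is, has Hodge group $\mathrm{Sp}_{2g}$.*

*Proof.* Let $G\subset\mathrm{Sp}_{2g}$ be the Hodge group of a very general point of $Y$. It is connected and reductive, and acts irreducibly on $\mathbb Q^{2g}$. The variety $Y$ lies in the Hermitian symmetric domain of $G$.

Write $\mathfrak g_{\mathbb C}=\mathfrak p^-\oplus\mathfrak k_{\mathbb C}\oplus\mathfrak p^+$. The complexified isotropy group has a dense orbit in $\mathfrak p^+$, so $\dim Y\le\dim\mathfrak p^+\le\frac13\dim G$. It therefore suffices to show that $\dim G\le g^2+g$ when $G\ne\mathrm{Sp}_{2g}$.

The representation $\mathbb C^{2g}$ is a sum of $m$ irreducible representations of the same dimension $q=2g/m$.

- Suppose $m\ge2$. Then $\mathbb C^{2g}$ is an orthogonal sum of symplectic irreducible summands and of pairs of dual isotropic ones. Hence $\dim G\le mq(q+1)/2\le g^2+g$.
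- Suppose $m=1$ and $\mathfrak g_{\mathbb C}$ is not simple. Then it is semisimple, and $\mathbb C^{2g}$ is a tensor product of spaces of dimensions $q_1,q_2\ge2$. Hence $\dim G\le q_1^2+q_2^2-2\le g^2+2$.
- Suppose $m=1$ and $\mathfrak g_{\mathbb C}$ is simple. By the list of smallest representations, an irreducible simple subalgebra of $\mathfrak{gl}_q$ other than $\mathfrak{sl}_q,\mathfrak{so}_q,\mathfrak{sp}_q$ has dimension at most $4q$. Hence $\dim G\le8g\le g^2+g$. ∎

An irreducible subset of $\mathbb H_g$ is called *algebraic* if it is a component of the intersection of $\mathbb H_g$ with an algebraic subvariety of the compact dual. We use the Ax–Schanuel theorem in the following form.

**Theorem 2.2** ([MPT, Theorem 1.1]). *Let $W\subset\mathbb H_g$ be irreducible and algebraic, and let $Y$ be a subvariety. Any component of $W\cap Y$ of dimension greater than $\dim W-\operatorname{codim}Y$ lies in a proper weakly special subvariety.*

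Since $\mathrm{Sp}_{2g}$ is almost simple, a proper weakly special subvariety through a Hodge generic point is a point.

### 2.2. Theta functions

Let $\varphi:\mathbb Q^g\to\mathbb C$ be supported on $\frac1M\mathbb Z^g$ and periodic under $M\mathbb Z^g$, for some integer $M\geq 1$. The *theta function* attached to $\varphi$ is

$$f(\tau,z)=\sum_{\xi\in\mathbb Q^g}\varphi(\xi)\,\mathbf e\big(\tfrac12\xi^t\tau\xi+\xi^tz\big).$$

The theta constants are exactly the functions $f(\tau,0)$ with $\varphi$ even. Since $\xi\xi^t$ determines $\pm\xi$, the even function $\varphi$ is determined by $f(\tau,0)$. In particular, the $\theta[\varepsilon,\eta]$ are linearly independent when $(\varepsilon,\eta)$ runs over representatives of $(\mathbb Q/\mathbb Z)^{2g}/\pm1$ other than the odd half-integral characteristics.

Suppose $\varphi\ne0$. Then $f_\tau=f(\tau,\cdot)$ is nonzero for every $\tau$, and defines a divisor on $\mathbb C^g/M\Lambda_\tau\cong A_\tau$. Let $\operatorname{Sing}f_\tau$ be the set where $f_\tau$ and its $z$-gradient vanish. For $0\le c\le g$, put

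$$\Sigma_c(f)=\{\tau\in\mathbb H_g:\ \dim\operatorname{Sing}f_\tau\ge g-c\}.$$

Thus $\Sigma_0(f)=\emptyset$. For sufficiently divisible $N$, the function $f$ defines an algebraic divisor on the universal abelian variety over $\mathcal A_g(N)$, written with fibres $\mathbb C^g/N\Lambda_\tau$ (see [Ig, GH]). Hence $\Sigma_c(f)$ is the preimage of a closed algebraic subset of $\mathcal A_g(N)$. The same is true of $\operatorname{Sing}F$ for a theta constant $F$.

With $z=(z_0,z')$, the Fourier–Jacobi expansion of $f$ is

$$f(\tau,z)=\sum_{\alpha\in\frac1M\mathbb Z}\mathbf e\big(\tfrac12\alpha^2w+\alpha z_0\big)\,f_\alpha(\tau',z'+\alpha b).\tag{2.1}$$

Here $f_\alpha$ is the theta function of $\varphi(\alpha,\cdot)$ in dimension $g-1$. The set of $\alpha$ with $f_\alpha\neq0$ is nonempty, discrete and periodic.

**Example 2.3.** The locus $\mathbb H_1\times\mathbb H_{g-1}$ has codimension $g-1$. A thetanull vanishes on it if its characteristic is odd on both factors. This gives $2^{g-2}(2^{g-1}-1)$ linearly independent theta constants with a common zero locus of codimension at most $g-1$.

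## 3. Proof of Theorem A

The proof has three steps.

1. A simple subvariety of small codimension has rank one limits with simple abelian part.
2. Passing to such a limit either lowers the codimension of our subvariety by more than $g/3$, or halves the codimension of the singular locus of an auxiliary divisor.
3. Neither can happen often enough for a counterexample to exist.

We begin with step (1). Assume $g\ge10$, fix $\Gamma=\Gamma_g(N)$ with $N\ge3$, and set

$$n=\Big\lfloor\frac{g-2}4\Big\rfloor,\qquad\delta(g)=\Big\lfloor\frac{n^2}4\Big\rfloor,\qquad\text{so that}\qquad\frac{(g-5)^2-16}{64}\le\delta(g)\le\frac{g^2}{64}.\tag{3.1}$$

On $\mathbb Q(\sqrt2,i)^n$, take the diagonal Hermitian form with $\lfloor n/2\rfloor$ entries equal to $\sqrt2$ and the others equal to $1$. Let $H$ be its special unitary group, viewed over $\mathbb Q$. Then

$$H(\mathbb R)=\mathrm{SU}(\lceil n/2\rceil,\lfloor n/2\rfloor)\times\mathrm{SU}(n).$$

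The trace of the imaginary part of the form gives $H\subset\mathrm{Sp}_{4n}$. The corresponding unitary Shimura domain $\mathcal D\subset\mathbb H_{2n}$ is an algebraic $H(\mathbb R)$-orbit of dimension $\delta(g)$. The form is definite at one real place, so arithmetic subgroups of $H$ act cocompactly on $\mathcal D$.

For $m\in\{g-1,g\}$ we have $m>4n$. Fix a simple point $\rho_m\in\mathbb H_{m-2n}$, and embed $W_m=\mathcal D\times\{\rho_m\}$ block-diagonally in $\mathbb H_m$.

**Lemma 3.1.** *For every $d$, the elements $\gamma\in\mathrm{Sp}_{2m}(\mathbb Q)$ with $\gamma W_m\cap\mathcal N_d=\emptyset$ are dense in $\mathrm{Sp}_{2m}(\mathbb R)$.*

*Proof.* View $\mathbb H_m$ as the space of polarized Hodge structures on $\mathbb Z^{2m}$. Let $\mathbb Q^{2m}=U_1\oplus U_2$, with $\dim U_1=4n$, be the orthogonal splitting that defines $W_m$. Fix a prime $\ell>d$ and consider the condition

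$$\text{the symplectic form is divisible by $\ell$ on }\ \gamma(U_1\otimes\mathbb Q_\ell)\cap\mathbb Z_\ell^{2m}.\tag{3.2}$$

It is preserved by left multiplication by $\mathrm{Sp}_{2m}(\mathbb Z_\ell)$, so it defines an open subset of $\mathrm{Sp}_{2m}(\mathbb Q_\ell)$.

This subset is nonempty. Indeed, let $x_j,y_j$ be a symplectic basis of $\mathbb Z^{2m}$. The vectors $x_j$ and $\ell y_j+x_{2n+j}$, for $1\le j\le2n$, span a primitive sublattice on which the form is $\ell$ times a unimodular one. By Witt's theorem, its rational span is a translate of $U_1$. By weak approximation, the rational $\gamma$ satisfying (3.2) are therefore dense in $\mathrm{Sp}_{2m}(\mathbb R)$.

Take such a $\gamma$, and an abelian variety $B$ parametrized by $\gamma W_m$. The spaces $\gamma U_1,\gamma U_2$ define complementary abelian subvarieties $B_1,B_2$. The second is simple and $\dim B_2>\dim B_1$, so $B_2$ occurs exactly once among the isogeny factors of $B$.

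Let $S,S'$ be any nonzero complementary abelian subvarieties of $B$. One of them does not have $B_2$ as an isogeny factor. It maps trivially to $B/B_1$, so it lies in $B_1$. By (3.2) its degree is divisible by $\ell$. Since $\deg S=\deg S'$, we get $B\notin\mathcal N_d$. ∎

**Lemma 3.2.** *Let $W\subset\mathbb H_g$ be either $W_g$ or $\{i\}\times W_{g-1}$. Let $Y$ be a simple subvariety of codimension $\sigma\le\delta(g)$. Then the interior $\Omega(Y,W)$ of the set*

$$\{\gamma\in\mathrm{Sp}_{2g}(\mathbb R):\ \gamma W\cap\Gamma Y\ne\emptyset\}$$

*is dense in $\mathrm{Sp}_{2g}(\mathbb R)$.*

*Proof.* By Lemma 2.1, $Y$ has a smooth Hodge generic point $\tau$. Choose $\gamma_0$ with $\tau\in\gamma_0W$. By Theorem 2.2, the intersection $\gamma_0W\cap Y$ has dimension exactly $\delta(g)-\sigma$ at $\tau$. So a suitable $\sigma$-dimensional submanifold of $\gamma_0W$ meets $Y$ in the isolated point $\tau$. The local intersection number is positive, and hence the intersection persists for all $\gamma$ near $\gamma_0$.

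Thus $\Omega(Y,W)$ is nonempty and open. It is invariant under $\Gamma$ on the left and under $H(\mathbb R)$ on the right. By Moore's theorem [Mo], every closed noncompact subgroup of $\mathrm{Sp}_{2g}(\mathbb R)$ acts ergodically on $\Gamma\backslash\mathrm{Sp}_{2g}(\mathbb R)$. So $\Omega(Y,W)$ has full measure. ∎

**Proposition 3.3.** *Let $Y\subset\mathbb H_g$ be a simple subvariety of codimension $\sigma\le\delta(g)$. There is a connected, locally closed complex submanifold $Y_0\subset\mathbb H_{g-1}\times\mathbb C^{g-1}$ of codimension $\sigma$ such that:*

*(i) $\tau'$ is simple for very general $(\tau',b)\in Y_0$;*

*(ii) for every $(\tau',b)\in Y_0$ there are simple points $\tau_j\in\Gamma Y$ with $(\tau'_j,b_j)\to(\tau',b)$ and $\operatorname{Im}w_j\to\infty$.*

*Proof.* Let $\overline Y$ be the closure of the image of $Y$ in the partial compactification. We first show that, for every $d$, the set $\overline Y\cap\Delta$ has a point with $\tau'\notin\mathcal N_d$.

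Let $P\subset\mathrm{Sp}_{2g}$ be the parabolic subgroup corresponding to $\Delta$. It is the stabilizer of a rational line. As a $\mathbb Q$-variety it is $\mathrm{Sp}_{2g-2}\times\mathbb G_m\times\mathbb A^{2g-1}$, and we write $\gamma_p$ for the first component of $p\in P$. For $(t,\omega)\in\mathbb H_1\times\mathbb H_{g-1}$, the point $p\cdot(t,\omega)$ has coordinates

$$\tau'=\gamma_p\omega,\qquad b=b_p(\omega),\qquad w=\kappa_pt+w_p(\omega),\tag{3.3}$$

where $\kappa_p>0$ and $b_p,w_p$ are holomorphic.

Every $\Gamma$-orbit in $\mathrm{Sp}_{2g}(\mathbb R)/P(\mathbb R)=\mathbb P^{2g-1}(\mathbb R)$ is dense. This is because powers of a transvection in $\Gamma$ move a given line towards any rational line not orthogonal to it. Hence $\Omega=\Omega(Y,\{i\}\times W_{g-1})$ meets $P(\mathbb R)$. By Lemma 3.1 we may choose

$$p\in\Omega\cap P(\mathbb Q)\qquad\text{with}\qquad\gamma_pW_{g-1}\cap\mathcal N_d=\emptyset.$$

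The group $\Gamma_1=H(\mathbb Q)\cap p^{-1}\Gamma p$ acts cocompactly on $W_{g-1}$. The condition $p\cdot(t,\omega)\in\Gamma Y$ defines a closed analytic subset of $\mathbb H_1\times(\Gamma_1\backslash W_{g-1})$. By the proper mapping theorem, its projection to $\mathbb H_1$ is closed and analytic. This projection contains a neighbourhood of $i$, since $pu\in\Omega$ for all $u\in\mathrm{SL}_2(\mathbb R)$ near the identity. So it is all of $\mathbb H_1$.

Let $\operatorname{Im}t\to\infty$, keeping the corresponding $\omega$ in a compact subset of $W_{g-1}$. By (3.3), a subsequence converges to a point of $\overline Y\cap\Delta$ with $\tau'\in\gamma_pW_{g-1}$. This proves the claim.

The algebraic set $\overline Y\cap\Delta$ has finitely many components, each of codimension $\sigma$ in $\Delta$. One of them is therefore not mapped into any $\mathcal N_d$. Take for $Y_0$ a lift of a small connected open subset of its smooth locus. Then (i) holds by Baire's theorem, and (ii) holds because simple points are dense in $Y$. ∎

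After shrinking $Y_0$, we may assume that its projection to $\mathbb H_{g-1}$ is a submersion onto a connected submanifold $Y_1$. Let $r$ be the codimension of the fibres in $\mathbb C^{g-1}$. Then

$$\operatorname{codim}Y_1=\sigma-r.\tag{3.4}$$

We turn to step (2), which uses two elementary consequences of simplicity.

**Lemma 3.4.** *Let $B$ be a simple abelian variety of dimension $m$.*

*(i) A nontrivial continuous character $B\to\mathbb R/\mathbb Z$ is surjective on every closed irreducible subvariety $S$ of positive dimension.*

*(ii) If $S,S'\subset B$ are smooth locally closed subvarieties, then*

$$R(S,S')=\{(x,y)\in S\times S':\ T_xS+T_yS'\ne T_0B\}$$

*has dimension at most $m-1$.*

*Proof.* Every curve in $B$ generates $B$, so no nonzero holomorphic one-form restricts to zero on a curve.

(i) The character is locally the real part of a nonconstant affine function $l$. If it misses a value on $S$, it lifts to a pluriharmonic function on $S$, which must be constant. Then $dl$ restricts to zero on $S$, a contradiction.

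(ii) The projectivized conormal bundle of $S$ has dimension at most $m-1$. Its map to $\mathbb P(T_0^*B)$ has finite fibres, by the first sentence of the proof. The same holds for $S'$. Their fibre product over $\mathbb P(T_0^*B)$ thus has dimension at most $m-1$, and it surjects onto $R(S,S')$. ∎

**Lemma 3.5.** *Keep the notation $Y,Y_0,Y_1,r$. Suppose that $\Gamma Y\subset\Sigma_c(h)$, where $h\neq0$ is a theta function and $c\le g-1$. Let $\tau'\in Y_1$ be simple, and let $\alpha<\beta$ be consecutive indices of nonzero Fourier–Jacobi coefficients of $h$. Then:*

*(i) $\tau'\in\Sigma_c(h_\alpha)$;*

*(ii) either $r\ge g-c$, or $\tau'\in\Sigma_{\lfloor c/2\rfloor}(h_\alpha)\cup\Sigma_{\lfloor c/2\rfloor}(h_\beta)$.*

*Proof.* Put $\nu=g-c\ge1$, and let $\Phi\subset\mathbb C^{g-1}$ be the fibre of $Y_0$ over $\tau'$. For $b\in\Phi$ and $\mu\in\mathbb Q$, define

$$\Psi_{\mu,b}(\zeta,z')=\sum_a\mathbf e(a\zeta)\,h_a(\tau',z'+ab),$$

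where $a$ runs over the one or two indices closest to $\mu$ among those with $h_a\ne0$. We claim that

$$\dim\operatorname{Sing}\Psi_{\mu,b}\ge\nu.\tag{3.5}$$

Take $\tau_j$ as in Proposition 3.3(ii), and let $\epsilon$ be the minimum of $\frac12a^2-a\mu$ over the indices with $h_a\neq0$. By (2.1), the functions

$$\Psi_j(\zeta,z')=\mathbf e(-\epsilon w_j)\,h\big(\tau_j,(\zeta-\mu w_j,z')\big)$$

converge locally uniformly to $\Psi_{\mu,b}$.

The singular locus of $h_{\tau_j}$ in $\mathbb C^g/M\Lambda_{\tau_j}$ has a component of dimension at least $\nu$. By Lemma 3.4(i), this component contains a point $\tau_ju_j+v_j$, with $u_j,v_j\in\mathbb R^g$, such that $u_j=(-\mu,u'_j)$. By periodicity we may take $u'_j$ and $v_j=(v_{j,0},v_j')$ bounded. In the coordinates $(\zeta,z')$ this point is

$$\big(b_j^tu_j'+v_{j,0},\ -\mu b_j+\tau'_ju'_j+v'_j\big),$$

which stays bounded. So the sets $\operatorname{Sing}\Psi_j$ have local dimension at least $\nu$ along a bounded sequence of points.

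The local dimension of a zero set is upper semicontinuous under locally uniform convergence of its equations. Applying this at a limit point of the sequence gives (3.5).

For $\mu=\alpha$ there is a single term. Then $\operatorname{Sing}\Psi_{\mu,b}$ is the product of $\mathbb C$ with a translate of $\operatorname{Sing}h_\alpha(\tau',\cdot)$. The latter therefore has dimension at least $\nu-1=(g-1)-c$, which is (i).

For (ii), take $\mu=(\alpha+\beta)/2$, and write $x=z'+\alpha b$ and $y=z'+\beta b$. Omitting $\tau'$ from the notation, the equations of $\operatorname{Sing}\Psi_{\mu,b}$ become

$$h_\alpha(x)=h_\beta(y)=0,\qquad\mathbf e(\alpha\zeta)\nabla h_\alpha(x)+\mathbf e(\beta\zeta)\nabla h_\beta(y)=0.\tag{3.6}$$

Let $B=\mathbb C^{g-1}/M\Lambda_{\tau'}$. Stratify the zero sets of $h_\alpha$ and $h_\beta$ in $B$ by finitely many smooth irreducible subvarieties, taking the components of the loci with nonzero gradient as strata. Call the remaining strata *singular*. Let $R\subset B\times B$ be the union of the sets $R(S,S')$, with $S$ a stratum for $h_\alpha$ and $S'$ a stratum for $h_\beta$. By Lemma 3.4(ii), $\dim R\le g-2$. Put

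$$R_b=\{(x,y)\in R:\ y-x=(\beta-\alpha)b\}.$$

Suppose first that $\dim R_b\ge\nu-1$ for all $b\in\Phi$. Since $\dim\Phi=g-1-r$, we get

$$(g-1-r)+(\nu-1)\le g-2,$$

that is, $r\ge\nu$.

Otherwise, fix $b\in\Phi$ with $\dim R_b<\nu-1$. The solutions $(\zeta,z')$ of (3.6) with $(x,y)\in R_b$ lie in countably many manifolds of dimension less than $\nu$.

At any other solution, both gradients vanish. Indeed, if they did not, they would be nonzero and proportional, which would put $(x,y)$ in $R$. So $x$ and $y$ lie in singular strata $S,S'$ whose tangent spaces span $T_0B$. By transversality, these solutions lie in a manifold of dimension $g-\operatorname{codim}S-\operatorname{codim}S'$. By (3.5), some pair of singular strata satisfies

$$\operatorname{codim}S+\operatorname{codim}S'\le g-\nu=c.$$

One of the two has codimension at most $c/2$. ∎

We say that a triple $(g,\sigma,c)$, with $c\le g$, *occurs* if there are a theta constant $F\ne0$, a theta function $h\ne0$, and a simple subvariety

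$$Y\subset\operatorname{Sing}F\cap\Sigma_c(h)\subset\mathbb H_g$$

of codimension $\sigma$. Necessarily $c\ge1$.

**Proposition 3.6.** *Suppose that $(g,\sigma,c)$ occurs, with $g\ge10$ and $\sigma\le\delta(g)$. Then a triple $(g-1,\sigma',c')$ occurs such that $\sigma'\le\sigma$, $c'\le c$, and*

$$c'\le c/2\qquad\text{or}\qquad\sigma'<\sigma-g/3.$$

*Proof.* Write $F=f(\cdot,0)$, where $f$ is attached to an even function $\varphi$. Choose $\xi$ with $\varphi(\xi)\ne0$. After changing coordinates by $\mathrm{GL}_g(\mathbb Z)\subset\mathrm{Sp}_{2g}(\mathbb Z)$, we may assume that the first coordinate of $\xi$ is zero. Then $F'=f_0(\cdot,0)$ is a nonzero theta constant in dimension $g-1$, and

$$F(\tau)=F'(\tau')+2\sum_{\alpha>0}\mathbf e\big(\tfrac12\alpha^2w\big)f_\alpha(\tau',\alpha b).$$

Choose $N$ so that $\operatorname{Sing}F$ and $\Sigma_c(h)$ are $\Gamma$-invariant, and take $Y_0,Y_1,r$ as above. We pass to the limit along the sequences of Proposition 3.3(ii). The equations $F=\partial_{\tau'}F=0$ give

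$$Y_1\subset\operatorname{Sing}F'.$$

Let $a>0$ be the least positive index with $f_a\neq0$. Dividing the equations $\partial_wF=\partial_bF=0$ by $\mathbf e(\frac12a^2w)$ and passing to the limit gives

$$f_a(\tau',ab)=0,\qquad\nabla f_a(\tau',ab)=0\qquad\text{on }Y_0.$$

Hence $Y_1\subset\Sigma_r(f_a)$.

Let $c'$ be minimal such that $Y_1\subset\Sigma_{c'}(h')$ for some nonzero Fourier–Jacobi coefficient $h'$ of $f$ or of $h$. We have just seen that $c'\le r\le g-1$. A component of $\operatorname{Sing}F'\cap\Sigma_{c'}(h')$ containing $Y_1$ is a simple subvariety. By (3.4), its codimension $\sigma'$ is at most $\sigma-r$. So $(g-1,\sigma',c')$ occurs.

We claim that $c'\le c$, and that either $c'\le c/2$ or $r\ge g-c$. Both statements are clear if $c=g$. If $c<g$, they follow from Lemma 3.5 applied at a very general point of $Y_1$. Such a point is simple, and lies in one of the countably many sets $\Sigma_j(h_\alpha)$ only if that set contains $Y_1$.

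Finally, if $c'>c/2$, then $r\ge g-c$ and $2r\ge2c'>c$. Adding these gives $r>g/3$. ∎

It remains to carry out step (3). Suppose that Theorem A fails for some $g\ge100$ and $F=f(\cdot,0)$, with $f$ even in $z$. The origin is a singular point of $f_\tau$ wherever $F(\tau)=0$. So $(g,\sigma,g)$ occurs for some $\sigma\le g^2/100$.

For every integer $g'\ge0.87g$, inequality (3.1) gives

$$\delta(g')\ge\frac{(0.82g)^2-16}{64}\ge\frac{g^2}{100}.\tag{3.7}$$

We can therefore apply Proposition 3.6 successively in dimensions $g,g-1,\dots,\lceil0.87g\rceil$. This makes more than $0.13g$ applications.

The third entry of the triple never increases and is always at least $1$. So the first alternative holds at most $\log_2g\le0.07g$ times. In each of the remaining applications, of which there are more than $0.06g$, the codimension drops by more than $0.29g$. The total drop exceeds $0.017g^2>\sigma$, which is impossible. This proves Theorem A. ∎

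## 4. Proof of Theorem B

Throughout this section $g\ge100$. The local assertion follows from Theorem A by a dimension count. For irreducibility we use the compact Shimura varieties of Section 3 a second time.

**Lemma 4.1.** *Let $F_1,\dots,F_s$ be linearly independent theta constants, with $s\geq 1$ arbitrary. Let $D\subset\mathbb H_g$ be the locus where they all vanish and their differentials are linearly dependent. At each of its simple points, $D$ has codimension greater than $g^2/100-s+1$.*

*Proof.* Let $\mathbb P^{s-1}$ parametrize the nonzero linear combinations $F$ of the $F_j$, and put

$$I=\{(\tau,[F])\in\mathbb H_g\times\mathbb P^{s-1}:\ \tau\in\operatorname{Sing}F\}.$$

Let $\tau$ be simple. By Theorem A, at every point of $I$ over $\tau$, the fibre of $I\to\mathbb P^{s-1}$ has dimension less than $\dim\mathbb H_g-g^2/100$. So $I$ has dimension less than $\dim\mathbb H_g-g^2/100+s-1$ at each such point. The projection $I\to\mathbb H_g$ is proper and its image contains $D$, which gives the bound. ∎

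**Proposition 4.2.** *In the situation of Theorem B, the scheme $V$ is normal of codimension $s$ at each simple point.*

*Proof.* Outside the image of $D$, the scheme $V$ is smooth of codimension $s$. At a simple point, $D$ has codimension at least $s+2$, by Lemma 4.1 and the inequality $2s\le g^2/100$. Since $V$ is defined by $s$ equations, it is a complete intersection there, and is regular in codimension one. Serre's criterion applies. ∎

**Proposition 4.3.** *In the situation of Theorem B, exactly one irreducible component of $V$ contains simple points.*

*Proof.* Let $Z_1,\dots,Z_t$ be the components containing simple points, where a priori $t\ge0$. They have codimension $s$. Choose subvarieties $\widetilde Z_j\subset\mathbb H_g$ lying over them.

The non-normal locus of $V$ and the other components of $V$ have no simple points. They are therefore contained in some $\mathcal N_d$. Hence $V\setminus\mathcal N_d$ is the disjoint union of the closed subsets $Z_j\setminus\mathcal N_d$.

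By (3.7), $s<\delta(g)$. By Lemma 3.2, the intersection of the sets $\Omega(\widetilde Z_j,W_g)$ is open and dense. By Lemma 3.1, it contains a rational $\gamma$ with $\gamma W_g\cap\mathcal N_d=\emptyset$. Put

$$K=\big(H(\mathbb Q)\cap\gamma^{-1}\Gamma\gamma\big)\backslash W_g .$$

This is a compact connected manifold of dimension $\delta(g)$, and $\gamma$ induces an immersion $\iota:K\to\mathcal A_g(N)$. Its image avoids $\mathcal N_d$ and meets every $Z_j$.

Since $\iota$ is finite, the Hodge line bundle pulls back to an ample line bundle on $K$. The set $\iota^{-1}(V)$ is the common zero locus of its sections $\iota^*F_1^2,\dots,\iota^*F_s^2$. On an irreducible projective variety of dimension greater than $s$, the common zero locus of $s$ sections of an ample line bundle is nonempty and connected [La, Theorem 3.3.3]. Nonemptiness gives $t\ge1$, and connectedness gives $t\le1$. ∎

This proves Theorem B.

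*Proof of Corollary C.* For $g\ge200$ we have $g-1\le g^2/200$, so Theorem B applies to all $s\le g-1$. Every component of $V$ has codimension at most $s$, while a component without simple points has codimension at least $g-1$. So $V$ has pure codimension $s$.

If $s\le g-2$, every component has simple points. Then $V$ is irreducible and generically reduced. As a local complete intersection, it is reduced.

For sharpness, take thetanulls from Example 2.3. Any $g$ of them vanish on a locus of codimension $g-1$. The zero locus of any $g-1$ of them has the image of $\mathbb H_1\times\mathbb H_{g-1}$ as a component, and by Theorem B it also has a component with simple points. ∎

*Proof of Corollary D.* Let $Y\subset\mathbb H_g$ be a subvariety over $Z$. Suppose that $k+1$ linearly independent theta constants vanish on $Y$. At a smooth point of $Y$, their differentials lie in the $k$-dimensional conormal space. Hence $Y\subset D$, and Lemma 4.1 gives $k>g^2/100-k$, contrary to the hypothesis.

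At a very general $\tau\in Y$, the torsion point $\tau\varepsilon+\eta$ lies on the theta divisor only if $\theta[\varepsilon,\eta]$ vanishes on all of $Y$. The linear independence recalled in §2.2 now gives the result. ∎
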